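\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cOm}{\overline{\Omega}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}

\title[Unit density Brakke flows with obstacles]
{On the existence of unit density Brakke flows\\ with arbitrary obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{mean curvature flow, obstacle problem, Brakke flow, BV solution, Allen-Cahn equation}

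\begin{document}

\begin{abstract}
We study the obstacle problem for the mean curvature flow in every dimension $d\geq2$. For arbitrary measurable obstacles and any initial set of finite perimeter that respects them, we construct a global flow of sets whose reduced boundaries, with multiplicity one, satisfy Brakke's inequality and the distributional motion law, including on the contact set. The flows form a semigroup and obey the comparison principle. We assume neither non-fattening nor convergence of energies, so the result appears to be new even without obstacles. The proof combines the Allen-Cahn equation with forcing term and a selection argument based on inclusion of sets.
\end{abstract}
\maketitle

\section{Introduction}
Let $d\geq2$, and let $\{U_t\}_{t\geq0}$ be subsets of a $d$-dimensional domain $\Omega$ whose boundaries $M_t$ are smooth hypersurfaces. One says that $M_t$ moves by mean curvature when its normal velocity vector $v$ and its mean curvature vector $h$ satisfy
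\begin{equation}\label{mcf}
v=h\qquad\text{on } M_t,\ t>0.
\end{equation}
Singularities form in finite time, so global solutions must be understood in a weak sense. Level set solutions are due to Chen-Giga-Goto~\cite{CGG} and Evans-Spruck~\cite{ES1}, and flat flows to Almgren-Taylor-Wang~\cite{ATW} and Luckhaus-Sturzenhecker~\cite{LS}. In the formulation of Brakke~\cite{Br}, the surfaces are replaced by integral varifolds whose weight measures $\mu_t$ satisfy an integral inequality. Further constructions of Brakke flows were given by Ilmanen~\cite{I93,I94}, Kim-Tonegawa~\cite{KiT} and Stuvard-Tonegawa~\cite{ST}, and recently, from flat flows with $d\leq7$, by De Gennaro-Stuvard~\cite{DGS}.

In general these constructions relate the measures to the evolving sets only through the inequality $\mu_t\geq\|\nabla\chi_{U_t}\|$. The identity
\begin{equation}\label{unit}
\mu_t=\|\nabla\chi_{U_t}\|
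\end{equation}
excludes hidden boundaries and higher multiplicities. It gives the unit density hypothesis of the partial regularity theory \cite{Br,KaT,To}. It also makes $U_t$ a BV solution in the sense of \cite{LS}, where existence is proved under the assumption that the approximate perimeters converge. Flows satisfying \eqref{unit} are known to exist for mean convex data \cite{MS,DPL}, for almost every level set of a level set solution \cite{ES4,UL}, and for non-fattening data, by Ilmanen~\cite{I94} and, for anisotropic flows, by Antonini-De Rosa-Morini-Stuvard~\cite{ADMS}. For surfaces in $\R^3$ see also Bamler-Kleiner~\cite{BK}.

\bigskip

In the obstacle problem two disjoint sets $O_+$ and $O_-$ are given, and the flow is constrained by $O_+\subset U_t\subset\Omega\setminus O_-$. Formally \eqref{mcf} becomes $v=h+\lambda N$, where $N$ is the outward normal of the obstacles and the reaction $\lambda\geq0$ vanishes off the contact set. Almeida-Chambolle-Novaga~\cite{ACN} constructed flat flows for this problem, Mercier-Novaga~\cite{MN} obtained $C^{1,1}$ solutions for a short time, and Mercier~\cite{Me} developed the level set theory.

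Brakke flows with obstacles were constructed by Takasao~\cite{Ta} on the torus for $d=2,3$. There the obstacles satisfy a uniform interior ball condition, and the two obstacles and the initial surface are at positive distances from one another. The identity \eqref{unit} is obtained for a short time, when the initial density ratios are bounded by a constant less than $2$. Nik-Takasao~\cite{NT} proved existence for all $d\geq2$ in a bounded domain with a right-angle condition, for such obstacles and $C^1$ initial surfaces. In both papers Brakke's inequality holds only away from the obstacles, and no law of motion is obtained on the contact set. Laux-Takasao~\cite{LT} formulated this law as a variational inequality and proved that almost every level set of the viscosity solution is a BV solution. In their theorem the initial set and the obstacles are generic level sets of given functions, so they cannot be prescribed.

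In this paper we remove all these restrictions (see Theorem~\ref{main} below). Let $d\geq2$, let $\Omega$ be the torus or a bounded smooth domain, let $O_\pm$ be any measurable sets, and let $U_0$ be any set of finite perimeter with $O_+\subset U_0\subset\Omega\setminus O_-$. We construct a global flow which satisfies \eqref{unit} at every time, the variational inequality, and Brakke's inequality for all non-negative test functions, including those whose support meets the obstacles. The flows form a semigroup which is monotone in the initial set and in the obstacles. The case $O_\pm=\emptyset$ gives a unit density Brakke flow, which is also a BV solution, from every set of finite perimeter. As far as we know, this was open for general data.

As in \cite{MN,Ta}, we replace the constraint by a forcing term. Our Allen-Cahn equation approximates
\[
v=h+\Lambda(\chi_{O_+}-\chi_{O_-})\,n,
\]
where $n$ is the outward normal of $U_t$, and we let $\Lambda\to\infty$. To obtain \eqref{unit} we use the restarting idea of Ilmanen~\cite{I94}, which also underlies \cite{ADMS}. If the approximation can be restarted from $U_t$ at any time without changing the later sets, then the hidden boundary can be discarded. In those papers this property comes from uniqueness, that is, from non-fattening. Our contribution is to obtain it without uniqueness. We allow approximate solutions to jump by asymptotically negligible amounts, and we find a largest limit $T_tU$ among those produced by upward jumps. It is monotone in $U$ and satisfies $T_sT_tU\subset T_{t+s}U$. We then show that a minimal family with these two properties is a semigroup.

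\bigskip

The paper is arranged as follows. Section 2 contains the notation and the definition of weak solution. In Section 3 we study solutions of the Allen-Cahn equation with small jumps, and their limits. The semigroup is constructed in Section 4. In Section 5 we state and prove the existence theorem.

\section{Notation and assumptions}
Throughout, $d\geq2$ and $\Omega$ is either $\mathbb{T}^d=(\R/\mathbb{Z})^d$ or a bounded domain of $\R^d$ with smooth boundary. On the torus all conditions on $\partial\Omega$ are void. We write $|A|$ for the Lebesgue measure and $\|\cdot\|_1$ for the norm of $L^1(\Omega)$. Inclusions and equalities of measurable sets are understood up to null sets, and we identify a set with its characteristic function when we speak of convergence. We put $a\vee b=\max\{a,b\}$, $a\wedge b=\min\{a,b\}$ and $\mu(\phi)=\int\phi\,d\mu$.

We refer to \cite{AFP} for BV functions. The total variation measure $\|\nabla w\|$ of $w\in BV(\Omega)$ is regarded as a measure on $\cOm$ that vanishes on $\partial\Omega$. Let $U$ have finite perimeter in $\Omega$, with reduced boundary $M=\partial^*U$ and outward normal $n$. We write
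\[
\mu_U=\|\nabla\chi_U\|=\mathscr{H}^{d-1}\lfloor_M,\qquad P(U)=\mu_U(\Omega),\qquad \dive_MX=(I-n\otimes n):\nabla X.
\]
A vector field $h$ is the generalized mean curvature vector of $\mu_U$ in an open set $G\subset\Omega$ if $\int\dive_MX\,d\mu_U=-\int h\cdot X\,d\mu_U$ for all $X\in C^1_c(G;\R^d)$.

An \emph{obstacle} is a pair $O=(O_+,O_-)$ of disjoint measurable subsets of $\Omega$. Let $\cX(O)$ be the class of sets $U$ of finite perimeter with $O_+\subset U\subset\Omega\setminus O_-$. A \emph{datum} is a pair $y=(U,O)$ with $U\in\cX(O)$. We make no other assumption on the data. We write $O\leq O'$ if $O_+\subset O'_+$ and $O_-\supset O'_-$, and $(U,O)\leq(U',O')$ if in addition $U\subset U'$.

A vector field $X\in C^1(\cOm;\R^d)$ is \emph{admissible} for $O$ if it is tangent to $\partial\Omega$ and
\begin{equation}\label{adm}
\int_{O_\pm}\dive(fX)\,dx\geq0\qquad\text{for all non-negative } f\in C^1(\cOm).
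\end{equation}
For obstacles with $C^1$ boundary, \eqref{adm} says that $X$ does not point into them.

\begin{definition}\label{weak}
Let $\{U_t\}_{t\geq0}\subset\cX(O)$ be continuous in $L^1(\Omega)$, with $\sup_tP(U_t)<\infty$. Set $M_t=\partial^*U_t$, $\mu_t=\mu_{U_t}$ and $d\mu=d\mu_t\,dt$. We call $\{U_t\}$ a \emph{weak solution} with obstacle $O$ if there is $V\in L^2(\mu)$ such that the following hold with $v=Vn$.
\begin{enumerate}
\item[(i)] For all $0\leq t_1<t_2$ and $\phi\in C^1(\cOm\times[t_1,t_2])$,
\begin{equation}\label{transport}
\int_{U_t}\phi\,dx\Big|_{t=t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int_{U_t}\phi_t\,dxdt+\int_{t_1}^{t_2}\!\!\int\phi V\,d\mu_tdt.
\end{equation}
\item[(ii)] For a.e.\ $t$, every admissible $X$ satisfies
\begin{equation}\label{law}
\int(\dive_{M_t}X+v\cdot X)\,d\mu_t\geq0.
\end{equation}
\item[(iii)] For all $0\leq t_1<t_2$ and all non-negative $\phi\in C^1(\cOm\times[t_1,t_2])$,
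\begin{equation}\label{brakke}
\int\phi\,d\mu_t\Big|_{t=t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\{(\nabla\phi-\phi v)\cdot v+\phi_t\}\,d\mu_tdt.
\end{equation}
\end{enumerate}
\end{definition}

We say that $\{\mu_t\}$ is a \emph{unit density Brakke flow} in an open set $G$ if $\mu_t$ has generalized mean curvature $h\in L^2(\mu)$ in $G$ for a.e.\ $t$, and \eqref{brakke} holds with $h$ in place of $v$ for test functions compactly supported in $G\times[t_1,t_2]$.

\begin{remark}
Conditions (i) and (ii), together with (iii) for $\phi=1$, are modelled on the BV solutions of \cite{LT}. There the sign of $X\cdot N$ is prescribed only on the contact set. For $C^1$ obstacles with disjoint closures this makes no difference: add to $X$ a small multiple of a strictly outward field, and cut off away from $\spt\mu_t$. Since $X$ need not vanish on $\partial\Omega$, (ii) also contains the weak form of the right-angle condition.
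\end{remark}

A family $\{A_t\}_{t\in[0,T]}$ of open subsets of $\Omega$ is a \emph{smooth subsolution} if three conditions hold: $A_0$ is bounded in $\Omega$ by a compact smooth hypersurface without boundary; $A_t$ is the image of $A_0$ under a smooth isotopy with compact support in $\Omega$; and the outward normal velocity of $\Omega\cap\partial A_t$ is at most $h\cdot n$.

We will need the lower semicontinuity of the perimeter in a uniform form. Let $\cT$ be the set of $1$-Lipschitz functions $\phi:\cOm\to[0,1]$. It is compact in $C(\cOm)$, and its span is dense.

\begin{lemma}\label{modulus}
For each set $A$ of finite perimeter there is a continuous non-decreasing function $m_A:[0,\infty)\to[0,\infty)$ with $m_A(0)=0$ such that, for all $w\in BV(\Omega)$ and $\phi\in\cT$,
\[
\|w-\chi_A\|_1+\mu_A(\phi)-\|\nabla w\|(\phi)\leq m_A(\|w-\chi_A\|_1).
\]
\end{lemma}

\begin{proof}
Let $m(a)\in[0,P(A)]$ be the supremum of $\mu_A(\phi)-\|\nabla w\|(\phi)$ over $\phi\in\cT$ and $\|w-\chi_A\|_1\leq a$. Suppose that $w_k\to\chi_A$ in $L^1$ and $\phi_k\to\phi$ in $\cT$. For $\eta>0$ we have $\phi_k\geq(\phi-\eta)_+$ for large $k$, so by lower semicontinuity
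\[
\liminf_k\|\nabla w_k\|(\phi_k)\geq\mu_A((\phi-\eta)_+)\geq\mu_A(\phi)-\eta P(A).
\]
As $\cT$ is compact, it follows that $m(a)\to0$ as $a\to0$. Since $m$ is non-decreasing, we can take $m_A(a)=a+\int_1^2m(sa)\,ds$.
\end{proof}

\section{Allen-Cahn equation with forcing term}
In this section we define a class of approximate solutions which is closed under restarting, and we identify their limits when no energy is lost.

\bigskip

Put $W(s)=(1-s^2)^2/2$, $\sigma=\int_{-1}^1\sqrt{2W}\,ds$ and $\Phi(s)=\sigma^{-1}\int_{-1}^s\sqrt{2W(a)}\,da$. Then $\Phi$ is an increasing homeomorphism from $[-1,1]$ onto $[0,1]$. Let $\cH=\{u\in H^1(\Omega):|u|\leq1\}$. For an obstacle $O$ and a parameter $p=(\eps,\Lambda)\in\mathcal{P}:=(0,1)\times(1,\infty)$, we set $g=\Lambda(\chi_{O_+}-\chi_{O_-})$ and consider
\begin{equation}\label{ac}
\eps u_t=\eps\Delta u-\frac{W'(u)}{\eps}+g\sqrt{2W(u)}\qquad\text{in }\Omega\times(0,\infty)
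\end{equation}
with the homogeneous Neumann condition. This is the equation of \cite{Ta,NT} with a different $g$. Its energy density is $e=e_\eps(u)+b_p(u)$, where
\[
e_\eps(u)=\frac1\sigma\Big(\frac{\eps|\nabla u|^2}{2}+\frac{W(u)}{\eps}\Big),\qquad
b_p(u)=\Lambda\{\chi_{O_+}(1-\Phi(u))+\chi_{O_-}\Phi(u)\}.
\]
Note that $b_p(u)\geq0$ and $|\nabla\Phi(u)|\leq e_\eps(u)$.

\begin{proposition}\label{acprop}
For $u_0\in\cH$ there is a unique solution $u\in C([0,\infty);\cH)$ of \eqref{ac} with $u(0)=u_0$ and $u_t,\nabla^2u\in L^2(\Omega\times(0,T))$ for all $T$. If $O\leq O'$ and $u_0\leq u_0'$, the corresponding solutions with the same $p$ satisfy $u\leq u'$. Moreover
\begin{equation}\label{local}
\int_\Omega\phi e\,dx\Big|_{t=t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int_\Omega\Big\{\phi_te-\frac\eps\sigma(\phi u_t^2+u_t\nabla u\cdot\nabla\phi)\Big\}\,dxdt
\end{equation}
for $\phi\in C^1(\cOm\times[t_1,t_2])$, and for a.e.\ $t$ every admissible $X$ satisfies
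\begin{equation}\label{stress}
\int_\Omega\Big\{e\dive X-\frac\eps\sigma\nabla u\otimes\nabla u:\nabla X-\frac\eps\sigma u_t\nabla u\cdot X\Big\}\,dx\geq0.
\end{equation}
\end{proposition}

\begin{proof}
For $|u|\leq1$ the equation reads $u_t-\Delta u=\eps^{-1}(1-u^2)(2\eps^{-1}u+g)$. Extend the right-hand side by zero to $|u|>1$. It is then bounded, Lipschitz in $u$ and non-decreasing in $g$. The $L^2$ theory of the heat equation gives existence, uniqueness and the stated regularity. Comparison follows by testing with $(u-u')_+$ and using Gronwall's inequality. In particular $|u|\leq1$, because $\pm1$ are solutions. Since $\partial_ub_p=-g\sqrt{2W(u)}/\sigma$, an integration by parts gives \eqref{local}.

Put $w=\Phi(u)$. We multiply \eqref{ac} by $\sigma^{-1}X\cdot\nabla u$ and integrate by parts. The boundary terms vanish since $X$ is tangent to $\partial\Omega$, and we obtain
\[
\int_\Omega\frac\eps\sigma u_t\nabla u\cdot X\,dx=\int_\Omega\Big\{e_\eps(u)\dive X-\frac\eps\sigma\nabla u\otimes\nabla u:\nabla X+gX\cdot\nabla w\Big\}\,dx.
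\]
By density, \eqref{adm} holds for $f=w$ and $f=1-w$. Hence
\begin{align*}
\int_\Omega gX\cdot\nabla w\,dx&=\int_\Omega b_p(u)\dive X\,dx-\Lambda\int_{O_+}\dive((1-w)X)\,dx-\Lambda\int_{O_-}\dive(wX)\,dx\\
&\leq\int_\Omega b_p(u)\dive X\,dx,
\end{align*}
which proves \eqref{stress}.
\end{proof}

A \emph{state} is a pair $z=(w,\nu)$ of a function in $L^1(\Omega)$ and a finite measure on $\cOm$. To $u\in\cH$ and to a set $A$ of finite perimeter we assign the states
\[
z_p(u)=\big(\Phi(u),(e_\eps(u)+b_p(u))\,dx\big),\qquad z(A)=(\chi_A,\mu_A).
\]
The \emph{defect} of a jump from $z=(w,\nu)$ to $z'=(w',\nu')$ is
\[
D(z,z')=\|w-w'\|_1+\max_{\phi\in\cT}\{\nu'(\phi)-\nu(\phi)\}.
\]
Both terms are non-negative, and $D(z,z'')\leq D(z,z')+D(z',z'')$. The defect is not symmetric, since a loss of energy costs nothing. By Lemma~\ref{modulus},
\begin{equation}\label{down}
D(z_p(u),z(A))\leq m_A(\|\Phi(u)-\chi_A\|_1).
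\end{equation}

By the Modica-Mortola theorem (see \cite{Mo,St}), for every set $A$ of finite perimeter there are $r_A^\eps\in\cH$ such that $\Phi(r_A^\eps)\to\chi_A$ in $L^1$ and $\int_\Omega e_\eps(r^\eps_A)\,dx\to P(A)$ as $\eps\to0$. We fix one such family for each $A$, independently of any obstacle, and put
\[
\theta_A(p)=(1+\Lambda)\|\Phi(r_A^\eps)-\chi_A\|_1+\max_{\phi\in\cT}\Big|\int_\Omega\phi\,e_\eps(r_A^\eps)\,dx-\mu_A(\phi)\Big|.
\]
Lemma~\ref{modulus}, applied to $\phi$ and $1-\phi$, shows that $\theta_A(\eps,\Lambda)\to0$ as $\eps\to0$ for fixed $\Lambda$. If $U\in\cX(O)$, then $b_p(u)\leq\Lambda|\Phi(u)-\chi_U|$, and so
\begin{equation}\label{up}
D(z(U),z_p(r_U^\eps))\leq\theta_U(p).
\end{equation}
The next lemma says that joining to $u$ a set which it almost contains has a small defect, however large the energy of $u$ may be.

\begin{lemma}\label{join}
Let $u\in\cH$, and let $A$ have finite perimeter with $A\cap O_-=\emptyset$. Then
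\[
D\big(z_p(u),z_p(u\vee r_A^\eps)\big)\leq m_A\Big(\int_A(1-\Phi(u))\,dx+\theta_A(p)\Big)+\theta_A(p).
\]
\end{lemma}

\begin{proof}
Write $r=r_A^\eps$, $w=\Phi(u)$, $w_A=\Phi(r)$ and $a=\|w\wedge w_A-\chi_A\|_1$. Then $a\leq\int_A(1-w)\,dx+\theta_A(p)$, and
\[
\|w\vee w_A-w\|_1=\|w_A-w\wedge w_A\|_1\leq a+\|w_A-\chi_A\|_1.
\]
Almost everywhere we have
\begin{gather*}
b_p(u\vee r)-b_p(u)\leq\Lambda\chi_{O_-}w_A\leq\Lambda|w_A-\chi_A|,\\
e_\eps(u\vee r)-e_\eps(u)=e_\eps(r)-e_\eps(u\wedge r)\leq e_\eps(r)-|\nabla(w\wedge w_A)|.
\end{gather*}
Therefore the defect is at most
\[
a+\max_{\phi\in\cT}\{\mu_A(\phi)-\|\nabla(w\wedge w_A)\|(\phi)\}+\theta_A(p),
\]
and this is at most $m_A(a)+\theta_A(p)$ by Lemma~\ref{modulus}.
\end{proof}

\begin{definition}
Let $y=(U,O)$ be a datum and $\delta>0$. A \emph{$\delta$-chain from $y$} consists of times $0=s_0<\dots<s_J<s_{J+1}=\infty$, parameters $p_j=(\eps_j,\Lambda_j)$ with $\eps_j\leq\delta$ and $\Lambda_j\geq1/\delta$, and a function $u$ which on each interval $[s_j,s_{j+1})$ solves \eqref{ac} with parameter $p_j$ and some initial value $u(s_j)\in\cH$. We require that the states $z(t)=z_{p_j}(u(t))$, $t\in[s_j,s_{j+1})$, satisfy
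\[
\sum_{j=0}^JD(z(s_j-),z(s_j))\leq\delta,\qquad\text{where } z(0-):=z(U).
\]
\end{definition}

Along a chain we regard $\eps$ and $\Lambda$ as step functions of $t$, and $u_t$ is the derivative between the jumps. We write $z(t)=(w(t),e(t)\,dx)$ and $E(t)=\int_\Omega e(t)\,dx$. From \eqref{local} with $\phi=1$ we get
\begin{equation}\label{energy}
E(t)+\int_0^t\!\!\int_\Omega\frac\eps\sigma u_t^2\,dxdt\leq P(U)+\delta.
\end{equation}
Since $w_t=\sigma^{-1}\sqrt{2W(u)}\,u_t$ between the jumps, the Cauchy-Schwarz inequality gives
\begin{equation}\label{holder}
\|w(t)-w(s)\|_1\leq\sqrt2\,(P(U)+\delta)\sqrt{|t-s|}+\delta.
\end{equation}
The last term can be omitted if $s$ and $t$ lie in the same interval $[s_j,s_{j+1})$. Also, at every time,
\begin{equation}\label{bounds}
\|\nabla w\|(\Omega)\leq E,\quad\int_\Omega W(u)\,dx\leq\sigma\eps E,\quad\int_{O_+}(1-w)\,dx+\int_{O_-}w\,dx\leq\frac E\Lambda.
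\end{equation}

On maps from $[0,\infty)$ to $L^1(\Omega;[0,1])$ we use the metric
\[
\dist(w,w')=\sup_{t\geq0}2^{-t}\|w(t)-w'(t)\|_1
\]
of locally uniform convergence. A chain is said to converge if its function $w$ does. Let $\cS(y)$ be the set of all limits of $\delta_k$-chains from $y$ with $\delta_k\to0$.

\begin{proposition}\label{compact}
Let $y=(U,O)$ be a datum.
\begin{enumerate}
\item Every sequence of $\delta_k$-chains from $y$ with $\delta_k\to0$ has a convergent subsequence. The set $\cS(y)$ is non-empty and compact. Each $\gamma\in\cS(y)$ takes values in $\cX(O)$ and satisfies
\[
\gamma(0)=U,\quad P(\gamma(t))\leq P(U),\quad|\gamma(t)\triangle\gamma(s)|\leq\sqrt2P(U)\sqrt{|t-s|}.
\]
\item Let $0=\tau_0<\dots<\tau_J<\tau_{J+1}=\infty$, and let $\gamma:[0,\infty)\to\cX(O)$ be continuous with $\gamma(0)=U$. Suppose that, for each $j$, the map $\gamma(\tau_j+\cdot)$ agrees on $[0,\tau_{j+1}-\tau_j)$ with an element of $\cS(\gamma(\tau_j),O)$. Then $\gamma\in\cS(y)$. Moreover, for any $\delta>0$ there is a $\delta$-chain from $y$ within distance $\delta$ of $\gamma$ such that
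\[
E(t)\leq P(\gamma(\tau_j))+\delta\qquad\text{for } t\in[\tau_j,\tau_{j+1}),\ 0\leq j\leq J.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{energy} and \eqref{bounds}, the functions $w_k(t)$ lie in a fixed compact subset of $L^1$. A diagonal argument on rational times and \eqref{holder} give a convergent subsequence. The properties of the limit follow from \eqref{energy}--\eqref{bounds}. By \eqref{up}, $\delta$-chains exist for every $\delta$. The set $\cS(y)$ is closed by a diagonal argument, and hence compact by the Arzel\`a-Ascoli theorem. This proves (1).

For (2), choose for each $j$ a sequence of $\delta_k$-chains from $(\gamma(\tau_j),O)$ converging to the given element, with $\delta_k\to0$. Run the $k$-th of them on $[\tau_j,\tau_{j+1})$, shifted in time. The resulting functions $w_k$ converge to $\gamma$, and $w_k(\tau_j-)\to\chi_{\gamma(\tau_j)}$. By the triangle inequality through the state $z(\gamma(\tau_j))$ and by \eqref{down}, the defect at $\tau_j$, $j\geq1$, is at most
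\[
m_{\gamma(\tau_j)}\big(\|w_k(\tau_j-)-\chi_{\gamma(\tau_j)}\|_1\big)+\delta_k.
\]
Thus the total defect tends to zero. The bound on $E$ is \eqref{energy} for the $j$-th piece.
\end{proof}

Next we pass to the limit under the assumption that the energies converge. The argument adapts those of Luckhaus-Modica~\cite{LM} and Laux-Simon~\cite{LSi}.

\begin{proposition}\label{conditional}
Let $\delta_k\to0$, and let $\delta_k$-chains $u_k$ from $(U_0,O)$ converge to $\{U_t\}$. If $E_k(t)\to P(U_t)$ for every $t\geq0$, then $\{U_t\}$ is a weak solution with obstacle $O$.
\end{proposition}

\begin{proof}
Lemma~\ref{modulus}, applied to $\phi$ and $1-\phi$ for $\phi\in\cT$, shows that $e_k(t)\,dx\to\mu_t$ as measures on $\cOm$ for every $t$. Fix $0\leq t_1<t_2$ and put $Q=\Omega\times(t_1,t_2)$. Below, $\rightharpoonup$ denotes convergence as measures, tested against $C(\overline Q)$. By dominated convergence, $e_k\rightharpoonup\mu$. Set
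\[
a_k=\sqrt{\frac\eps\sigma}\,\nabla u_k,\qquad\beta_k=\sqrt{\frac{2W(u_k)}{\sigma\eps}},\qquad c_k=\sqrt{\frac\eps\sigma}\,(u_k)_t.
\]
These are bounded in $L^2(Q)$ by \eqref{energy}. With $b_k=b_p(u_k)$ we have
\[
e_k=\tfrac12(|a_k|^2+\beta_k^2)+b_k,\qquad\nabla w_k=\beta_ka_k,\qquad(w_k)_t=\beta_kc_k.
\]
The integral over $Q$ of $e_k-|\nabla w_k|=\frac12(|a_k|-\beta_k)^2+b_k$ tends to zero, by lower semicontinuity and Fatou's lemma. Hence $e_k-\beta_k^2\to0$ in $L^1(Q)$, and $\beta_k^2\rightharpoonup\mu$.

For $\xi\in C^1_c(Q;\R^d)$ with $|\xi|\leq1$, put $\mathcal{E}(\xi)=\int_Q(1-\xi\cdot n)\,d\mu$. The infimum of $\mathcal{E}$ is zero. Since $\frac12|a_k+\beta_k\xi|^2\leq e_k+\xi\cdot\nabla w_k$ and $\nabla\chi_{U_t}=-n\mu_t$, we have
\begin{equation}\label{tilt}
\limsup_k\int_Q|a_k+\beta_k\xi|^2\,dxdt\leq2\mathcal{E}(\xi),\qquad\int_Q|n-\xi|^2\,d\mu\leq2\mathcal{E}(\xi).
\end{equation}

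The jumps of $w_k$ have total $L^1$ norm at most $\delta_k$. So for $\phi\in C^1(\overline Q)$,
\[
\lim_k\int_Q\phi\beta_kc_k\,dxdt=\int_{U_t}\phi\,dx\Big|_{t=t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int_{U_t}\phi_t\,dxdt.
\]
By \eqref{energy} and $\beta_k^2\rightharpoonup\mu$, the modulus of this limit is at most $P(U_0)^{1/2}\|\phi\|_{L^2(Q,\mu)}$. Thus \eqref{transport} holds for some $V$ with $\int_QV^2\,d\mu\leq P(U_0)$, and $\beta_kc_k\rightharpoonup V\mu$. As $V\mu=\partial_t\chi_{U_t}$, the function $V$ does not depend on $t_1$ and $t_2$.

For $\phi,f\in C(\overline Q)$ with $\phi\geq0$ we have $\phi c_k^2\geq\phi(2f\beta_kc_k-f^2\beta_k^2)$. Letting $k\to\infty$ and then $f\to V$ in $L^2(\mu)$, we obtain
\begin{equation}\label{diss}
\liminf_k\int_Q\phi c_k^2\,dxdt\geq\int_Q\phi V^2\,d\mu.
\end{equation}
By \eqref{tilt} and the Cauchy-Schwarz inequality, the differences $c_ka_k+\beta_kc_k\xi$ and $a_k\otimes a_k-\beta_k^2\,\xi\otimes\xi$ have $L^1(Q)$ norms whose upper limits are at most $C\mathcal{E}(\xi)^{1/2}$. Here $C$ is independent of $\xi$. We let $k\to\infty$ and then $\mathcal{E}(\xi)\to0$, and find
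\begin{equation}\label{flux}
-c_ka_k\rightharpoonup Vn\,\mu,\qquad a_k\otimes a_k\rightharpoonup n\otimes n\,\mu.
\end{equation}

Multiply \eqref{stress} by a non-negative continuous function of $t$, integrate, and use \eqref{flux}. This gives \eqref{law} for each admissible $X$ and a.e.\ $t$. The admissible fields form a separable subset of $C^1(\cOm;\R^d)$, so the exceptional times can be chosen independently of $X$.

Finally let $\phi\in C^1(\overline Q)$ be non-negative. There is $C>0$ with $\phi(\cdot,t)/C\in\cT$ for all $t$, so the jumps increase $\int_\Omega\phi e_k\,dx$ by at most $C\delta_k$ in total. Summing \eqref{local} over the intervals between the jumps, we get
\[
\int_\Omega\phi e_k\,dx\Big|_{t=t_1}^{t_2}\leq\int_Q(\phi_te_k-\phi c_k^2-c_ka_k\cdot\nabla\phi)\,dxdt+C\delta_k.
\]
Now \eqref{diss} and \eqref{flux} yield \eqref{brakke}.
\end{proof}

\section{Maximal limit and semigroup}
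A \emph{selection} $S$ is a choice of an element $t\mapsto S_t^OU$ of $\cS(U,O)$ for every datum $(U,O)$. We call it \emph{monotone} if
\begin{equation}\label{mono}
(U,O)\leq(U',O')\quad\Longrightarrow\quad S_t^OU\subset S_t^{O'}U'\quad\text{for all } t\geq0.
\end{equation}
Our aim is a monotone selection which is a semigroup. Semiflow selection theorems such as \cite{CK} assume that a time shift of a solution is again a solution. We do not know this for $\cS$, because at a positive time the limit energy may exceed the perimeter. We use the order instead, and first construct a monotone selection satisfying
\begin{equation}\label{sub}
S_s^OS_t^OU\subset S_{t+s}^OU\qquad\text{for all data }(U,O)\text{ and all } s,t\geq0.
\end{equation}

To compare different approximations we must take all limits along the same parameters. For $\eta>0$ and finitely many sets $A_1,\dots,A_k$ of finite perimeter, the set
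\[
\{p\in\mathcal{P}:\eps<\eta,\ \Lambda>1/\eta,\ \theta_{A_i}(p)<\eta\ \text{for } 1\leq i\leq k\}
\]
is non-empty, as one sees by choosing $\Lambda$ first. These sets form a filter base, and we fix an ultrafilter $\omega$ containing it. Along $\omega$ we have $\eps\to0$, $\Lambda\to\infty$ and $\theta_A(p)\to0$ for every $A$. Recall that a map from $\mathcal{P}$ to a metric space has a limit along $\omega$ if it sends some member of $\omega$ into a compact set.

A \emph{list} for $y=(U,O)$ is a finite set $\kappa$ of pairs $(\tau,A)$, where $\tau\geq0$ and $A$ is a set of finite perimeter with $A\cap O_-=\emptyset$. We require that $(0,U)\in\kappa$. For $p\in\mathcal{P}$ we define $u^p$ as follows. Put $u^p(0-)=r_U^\eps$. At each time $\tau$ occurring in $\kappa$, put
\[
u^p(\tau)=u^p(\tau-)\vee\max\{r_A^\eps:(\tau,A)\in\kappa\}.
\]
Between these times, and after the last one, let $u^p$ solve \eqref{ac}. Write $w^p=\Phi(u^p)$. We apply \eqref{up}, and then Lemma~\ref{join} once for each pair in $\kappa$. Since $m_A$ is non-decreasing, the total defect of $u^p$, starting from $z(U)$, is at most
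\begin{equation}\label{total}
\theta_U(p)+\sum_{(\tau,A)\in\kappa}\Big\{m_A\Big(\int_A(1-w^p(\tau-))\,dx+\theta_A(p)\Big)+\theta_A(p)\Big\}.
\end{equation}
This is bounded on a member of $\omega$. On that set, \eqref{energy}--\eqref{bounds} show that $w^p$ is uniformly bounded in $BV(\Omega)$ and uniformly H\"older continuous between the times of $\kappa$. By the Arzel\`a-Ascoli theorem, $w^p$ converges along $\omega$ in the metric $\dist$ to a piecewise continuous map $\gamma_{y,\kappa}$. By \eqref{bounds} this map takes values in $\cX(O)$. The left limits converge as well, where we put $\gamma_{y,\kappa}(0-)=U$. Thus \eqref{total} converges along $\omega$ to the \emph{cost}
\[
c(y,\kappa)=\sum_{(\tau,A)\in\kappa}m_A\big(|A\setminus\gamma_{y,\kappa}(\tau-)|\big).
\]
In particular, for each $\delta>c(y,\kappa)$ there is a $\delta$-chain from $y$ within distance $\delta$ of $\gamma_{y,\kappa}$.

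Let $\cL(y)$ be the set of all limits of sequences $\gamma_{y,\kappa_k}$ with $c(y,\kappa_k)\to0$. By Proposition~\ref{compact}(1), every such sequence has a convergent subsequence, and $\cL(y)\subset\cS(y)$. The set $\cL(y)$ is closed, hence compact. It is non-empty because the list $\{(0,U)\}$ has cost zero.

\begin{lemma}\label{union}
Let $y\leq y'$, and let $\kappa$ and $\kappa'$ be lists for $y$ and $y'$, respectively. Then $\kappa''=\kappa\cup\kappa'$ is a list for $y'$, and
\[
\gamma_{y',\kappa''}(t)\supset\gamma_{y,\kappa}(t)\cup\gamma_{y',\kappa'}(t)\quad\text{for } t\geq0,\qquad c(y',\kappa'')\leq c(y,\kappa)+c(y',\kappa').
\]
\end{lemma}

\begin{proof}
The first claim holds since $O'_-\subset O_-$. For each $p$, the function defined by $(y',\kappa'')$ dominates those defined by $(y,\kappa)$ and $(y',\kappa')$. Indeed this is true at $t=0$, and it is preserved by the jumps and, by Proposition~\ref{acprop}, by the equation. This gives the inclusion. The inclusion also holds for left limits, including at $0-$ since $U\subset U'$. So no pair contributes more to the cost of $\kappa''$ than it did to the cost of the list it came from.
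\end{proof}

\begin{proposition}\label{maximal}
There is a monotone selection satisfying \eqref{sub}.
\end{proposition}

\begin{proof}
For each datum $y=(U,O)$, let $t\mapsto T_t^OU$ maximize $\int_0^\infty2^{-t}|\gamma(t)|\,dt$ over the compact set $\cL(y)$. We claim that
\begin{equation}\label{greatest}
\gamma(t)\subset T_t^{O'}U'\qquad\text{whenever }\gamma\in\cL(y),\ y\leq y'=(U',O')\text{ and } t\geq0.
\end{equation}
Take lists $\kappa_k$ and $\kappa'_k$, with costs tending to zero, which approximate $\gamma$ and $T^{O'}U'$. By Lemma~\ref{union}, a subsequence of $\gamma_{y',\kappa_k\cup\kappa_k'}$ converges to some $\gamma''\in\cL(y')$ with $\gamma''(t)\supset\gamma(t)\cup T_t^{O'}U'$ for all $t$. By maximality and continuity in time, $\gamma''(t)=T_t^{O'}U'$ for all $t$. This proves \eqref{greatest}, and in particular $T$ is monotone.

To prove \eqref{sub}, fix $y=(U,O)$ and $t>0$, and put $B=T_t^OU$ and $\hat y=(B,O)$. Take lists $\kappa_k$ with $c(y,\kappa_k)\to0$ and $\gamma_{y,\kappa_k}\to T^OU$. Then
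\[
\eta_k:=|B\setminus\gamma_{y,\kappa_k}(t-)|\to0.
\]
Given any list $\hat\kappa$ for $\hat y$, define a list for $y$ by
\[
\kappa_k^*=\kappa_k\cup\{(t+s,A):(s,A)\in\hat\kappa\}.
\]
By Lemma~\ref{union}, $\gamma_{y,\kappa_k^*}\supset\gamma_{y,\kappa_k}$. The function $u^p$ of $(y,\kappa_k^*)$ at time $t$ dominates that of $(\hat y,\hat\kappa)$ at time $0$, because the latter is $\max\{r_A^\eps:(0,A)\in\hat\kappa\}$. So comparison gives
\begin{equation}\label{shift}
\gamma_{y,\kappa_k^*}(t+s)\supset\gamma_{\hat y,\hat\kappa}(s)\qquad\text{for } s\geq0.
\end{equation}
We estimate the cost of $\kappa^*_k$. The pairs of $\kappa_k$ contribute at most $c(y,\kappa_k)$. By \eqref{shift}, a pair $(t+s,A)$ with $s>0$ contributes at most what $(s,A)$ contributes to $c(\hat y,\hat\kappa)$. A pair $(t,A)$ with $(0,A)\in\hat\kappa$ contributes at most $m_A(|A\setminus B|+\eta_k)$. Since $\hat\kappa$ is finite and each $m_A$ is continuous,
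\[
\limsup_kc(y,\kappa_k^*)\leq c(\hat y,\hat\kappa).
\]
Now let $\hat\kappa$ run through a sequence of lists, with costs tending to zero, which approximates $T^OB$, and choose $k$ large for each of them. Passing to a subsequence, we obtain $\gamma^*\in\cL(y)$ with $\gamma^*(t+s)\supset T_s^OB$ for all $s\geq0$. By \eqref{greatest}, $T_s^OB\subset T_{t+s}^OU$.
\end{proof}

\begin{proposition}\label{semigroup}
There is a monotone selection such that $S_s^OS_t^O=S_{t+s}^O$ for all $O$ and all $s,t\geq0$.
\end{proposition}

\begin{proof}
We write $S\leq S'$ if $S_t^OU\subset S_t'^OU$ for all $t$ and all data. First we observe that any non-increasing net of monotone selections converges, for each datum $y$, and that the limit is a monotone selection lying below every member. Indeed, the net has a cluster point in the compact set $\cS(y)$. Inclusions are preserved by $L^1$ limits, so each cluster point lies below every member of the net, and hence below every other cluster point. Thus the cluster point is unique, and \eqref{mono} passes to the limit.

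Let $\mathcal{M}$ be the set of monotone selections satisfying \eqref{sub}. It is non-empty by Proposition~\ref{maximal}. From now on we omit $O$. If $\{S^\alpha\}\subset\mathcal{M}$ is totally ordered and $S$ is its decreasing limit, then
\[
S_sS_tU\subset S^\alpha_sS_tU\subset S^\alpha_sS^\alpha_tU\subset S^\alpha_{t+s}U\qquad\text{for every }\alpha.
\]
So $S\in\mathcal{M}$. By Zorn's lemma $\mathcal{M}$ has a minimal element, which we again call $S$.

For a finite set $\pi=\{\tau_1<\dots<\tau_J\}\subset(0,\infty)$, with $\tau_0=0$ and $\tau_{J+1}=\infty$, define
\[
S_t^\pi=S_{t-\tau_j}S_{\tau_j-\tau_{j-1}}\cdots S_{\tau_1-\tau_0}\qquad\text{for } t\in[\tau_j,\tau_{j+1}).
\]
By Proposition~\ref{compact}(2), $S^\pi$ is a selection, and it is monotone. By \eqref{sub} and \eqref{mono}, adding a point to $\pi$ can only decrease $S^\pi$. Hence the net $\{S^\pi\}$ converges to a monotone selection $S'\leq S^\emptyset=S$.

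Let $t>0$ and $s\geq0$. If $t\in\pi$ and $\pi'=\{\tau-t:\tau\in\pi,\ \tau>t\}$, then
\[
S^\pi_{t+s}U=S^{\pi'}_sS^\pi_tU\supset S_s^{\pi'}S'_tU\supset S'_sS'_tU.
\]
The sets $\pi$ containing $t$ are cofinal, so $S'$ satisfies \eqref{sub}. By minimality $S'=S$. Therefore
\[
S_{t+s}U=S'_{t+s}U\subset S^{\{t\}}_{t+s}U=S_sS_tU\subset S_{t+s}U.\qedhere
\]
\end{proof}

\section{Existence of unit density solution with obstacles}
We can now prove the main result. For an obstacle $O$, let $\Gamma$ be the closure in $\cOm$ of $\Omega\cap(\partial O_+\cup\partial O_-)$, for any fixed representatives of $O_\pm$.

\begin{theorem}\label{main}
Let $d\geq2$, and let $\Omega$ be $\mathbb{T}^d$ or a bounded domain with smooth boundary. There are maps $S_t^O:\cX(O)\to\cX(O)$, defined for every $t\geq0$ and every pair $O=(O_+,O_-)$ of disjoint measurable sets, such that the following hold for every $U_0\in\cX(O)$. Here $U_t=S_t^OU_0$ and $\mu_t=\|\nabla\chi_{U_t}\|$.
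\begin{enumerate}
\item $S_0^O$ is the identity, $S_s^OS_t^O=S_{t+s}^O$, and the comparison principle \eqref{mono} holds.
\item The function $t\mapsto P(U_t)$ is non-increasing and right-continuous, and $|U_t\triangle U_s|\leq\sqrt2P(U_0)\sqrt{|t-s|}$.
\item $\{U_t\}_{t\geq0}$ is a weak solution with obstacle $O$ in the sense of Definition~\ref{weak}.
\item $\{\mu_t\}_{t\geq0}$ is a unit density Brakke flow in $\Omega\setminus\Gamma$, with $h=v$ there. If $Z$ is a Borel set with $|Z|=0$, then $v=0$ $\mu$-a.e.\ on $Z\times(0,\infty)$. In particular, $v=0$ on $\Gamma$ if $|\Gamma|=0$.
\item Let $\{A_t\}_{t\in[0,T]}$ be a smooth subsolution. If $A_0\subset U_0$ and $A_t\cap O_-=\emptyset$ on $[0,T]$, then $A_t\subset U_t$ on $[0,T]$. If $A_0\cap U_0=\emptyset$ and $A_t\cap O_+=\emptyset$ on $[0,T]$, then $A_t\cap U_t=\emptyset$ on $[0,T]$.
\item Suppose in addition that $O_\pm$ are open sets with $C^{1,1}$ boundaries and with disjoint closures contained in $\Omega$. Let $N$ be their outward normal and $H=\dive_\Gamma N$. Then for a.e.\ $t$ the measure $\mu_t$ has a generalized mean curvature vector $h\in L^2(\mu_t)$ in all of $\Omega$. Moreover, $\mu_t$-a.e.\ on $\Gamma$,
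\[
0=v=h+\lambda N\qquad\text{with}\quad0\leq\lambda\leq H.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Under the hypotheses of \cite[Theorem 5.1]{Ta}, with $M_0$ read as the reduced boundary, the measures $\mu_t$ and the function $\psi(\cdot,t)=\chi_{U_t}$ have all the properties proved there for the limit flow. The identity \eqref{unit} now holds for all $t\geq0$. One difference should be noted: our flow is a limit of chains. We do not claim that solutions of \eqref{ac} without jumps converge to it, or that it agrees with the flat flow of \cite{ACN}. The selection uses the axiom of choice, and we make no claim of uniqueness or about the multiplicity of tangent flows.
\end{remark}

\begin{remark}
By (4), the partial regularity theorems of \cite{KaT,To} apply. For a.e.\ $t>0$, the set $\spt\mu_t\cap(\Omega\setminus\Gamma)$ is a smooth hypersurface outside a relatively closed $\mathscr{H}^{d-1}$-null set. Property (5) shows that $U_t$ agrees with a classical flow of closed hypersurfaces as long as the latter exists and avoids the obstacles. It also constrains the flow when the obstacles are so rough that few vector fields are admissible. Bounded initial sets in $\R^d$ are covered too: take for $\Omega$ a large ball, and note that by (5) the flow stays in any smaller ball containing $U_0$.
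\end{remark}

\begin{remark}
Two natural strengthenings are false. Take $\Omega=B_4$ and $O_-=\emptyset$, where $B_r$ is the ball of radius $r$ about the origin.

First, \eqref{brakke} cannot be an equality. Let $O_+=B_1$ and $U_0=B_1\cup(B_3\setminus B_2)$. By (5), the outer two spheres shrink by mean curvature and $\partial B_1$ stays at rest, until the middle sphere reaches $\partial B_1$. At that time the perimeter drops by $2\mathscr{H}^{d-1}(\partial B_1)$.

Second, $h$ need not exist across a general obstacle. In the shells $B_{2^{-j}}\setminus\overline{B_{2^{-j-1}}}$, $j\geq1$, choose closed disjoint balls, finitely many in each shell, whose radii satisfy $\sum r_i^{d-1}<\infty=\sum r_i^{d-2}$. Let $U_0=O_+$ be the union of their interiors. The complement of finitely many disjoint closed balls is a stationary smooth subsolution. So (5) gives $U_t\subset O_+\cup B_{2^{-j}}$ for all $j$, that is, $U_t=O_+$. The first variation of $\mu_t$ has infinite mass near the origin.
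\end{remark}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $S$ be the selection of Proposition~\ref{semigroup}. Then (1) holds, and
\begin{equation}\label{restart}
(s\mapsto U_{\tau+s})\in\cS(U_\tau,O)\qquad\text{for every }\tau\geq0.
\end{equation}
By Proposition~\ref{compact}(1), the H\"older estimate holds and $P(U_t)$ is non-increasing. Being also lower semicontinuous, $P(U_t)$ is right-continuous. This gives (2).

Next we prove (3). Choose finite sets $\{0\}\subset\pi_1\subset\pi_2\subset\cdots$ whose union is dense in $[0,\infty)$ and contains the countably many discontinuity points of $P(U_t)$. Put $\tau_k(t)=\max\{\tau\in\pi_k:\tau\leq t\}$. Then $P(U_{\tau_k(t)})\to P(U_t)$ for every $t\geq0$. By \eqref{restart} and Proposition~\ref{compact}(2), there are $\frac1k$-chains from $(U_0,O)$ which converge to $\{U_t\}$ and satisfy
\[
E_k(t)\leq P(U_{\tau_k(t)})+\frac1k\qquad\text{for all } t\geq0.
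\]
On the other hand $\liminf_kE_k(t)\geq P(U_t)$ by lower semicontinuity. So $E_k(t)\to P(U_t)$ for every $t$, and Proposition~\ref{conditional} gives (3).

Now we show (4). If $X\in C^1_c(\Omega\setminus\Gamma;\R^d)$, then both $X$ and $-X$ are admissible, because $\chi_{O_\pm}$ is locally constant on $\Omega\setminus\Gamma$. Thus \eqref{law} gives $h=v$ in $\Omega\setminus\Gamma$, and \eqref{brakke} becomes Brakke's inequality there. By \eqref{transport}, the function $\chi(x,t)=\chi_{U_t}(x)$ belongs to $BV(\Omega\times(0,T))$ for each $T$, with $\partial_t\chi=V\mu$. The slicing theorem \cite[Section 3.11]{AFP} gives
\[
\int_{Z\times(0,T)}|V|\,d\mu=\int_Z|\partial_t\chi(x,\cdot)|((0,T))\,dx,
\]
which vanishes if $|Z|=0$.

For (5) we use a test function of the kind used for the avoidance principle in \cite{I94}. Consider the first assertion. By (1), $U_t$ contains $\tilde U_t=S_t^{(\emptyset,O_-)}U_0$, so it suffices to show $A_t\subset\tilde U_t$. Let $\rho(\cdot,t)$ be the signed distance to $\Omega\cap\partial A_t$, positive in $A_t$. For small $\rho_0>0$ it is smooth on $\{|\rho|\leq\rho_0\}$, and this set does not meet $\partial\Omega$. On $\{0\leq\rho\leq\rho_0\}$ we have $\nabla^2\rho\,\nabla\rho=0$ and, by the subsolution property, $\rho_t-\Delta\rho\leq C\rho$.

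Let $\phi=\zeta(\rho)$, where $\zeta\in C^2(\R)$ is non-decreasing, equals $(s_+)^3$ for $s\leq\rho_0/2$, and is constant for $s\geq\rho_0$. For a unit vector $n$, put $q=1-(n\cdot\nabla\rho)^2$, so that $|\nabla^2\rho:n\otimes n|\leq Cq$. Where $0\leq\rho\leq\rho_0/2$,
\begin{align*}
\phi_t-(I-n\otimes n):\nabla^2\phi&=3\rho^2(\rho_t-\Delta\rho+\nabla^2\rho:n\otimes n)-6\rho q\\
&\leq C\rho^3+(C\rho^2-6\rho)q\leq C\phi,
\end{align*}
provided $\rho_0$ is small. The same bound holds everywhere with a larger $C$, since $\phi$ is bounded below on $\{\rho\geq\rho_0/2\}$ and vanishes on $\{\rho\leq0\}$.

The fields $\pm\nabla\phi(\cdot,t)$ vanish near $\partial\Omega$, and they vanish with their first derivatives outside $A_t$. Hence they are admissible for $(\emptyset,O_-)$. Let $\tilde\mu_t=\mu_{\tilde U_t}$. Since $A_0\subset U_0$, we have $\tilde\mu_0(\phi(\cdot,0))=0$. So \eqref{brakke} and \eqref{law} for $\tilde U_t$ give
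\[
\int\phi\,d\tilde\mu_t\leq\int_0^t\!\!\int\{\phi_t-(I-n\otimes n):\nabla^2\phi\}\,d\tilde\mu_sds\leq C\int_0^t\!\!\int\phi\,d\tilde\mu_sds.
\]
By Gronwall's inequality $\tilde\mu_t(A_t)=0$. Therefore $\chi_{\tilde U_t}$ is constant on each component of $A_t$. The components move by an isotopy and $\tilde U_t$ is continuous in $L^1$, so this constant stays equal to $1$. The second assertion follows in the same way from $U_t\subset S_t^{(O_+,\emptyset)}U_0$.

Finally we prove (6). Fix a time at which \eqref{law} holds, $v\in L^2(\mu_t)$, and $v=0$ $\mu_t$-a.e.\ on $\Gamma$. By (3) and (4), almost every time has these properties. Let $R(X)$ denote the left-hand side of \eqref{law}. It is defined for Lipschitz fields $X$, since $M_t$ is rectifiable. It is also continuous under uniform convergence with bounded Lipschitz constants. Indeed, $M_t$ is covered up to a null set by countably many $C^1$ hypersurfaces, and on each of them the tangential derivatives converge weakly$^*$ in $L^\infty$.

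Let $X$ be Lipschitz with compact support in $\Omega$ and $X\cdot N\geq0$ on $\Gamma$. Take $Y\in C_c^\infty(\Omega;\R^d)$ with $Y\cdot N\geq1$ on $\Gamma$. If $X_j$ are mollifications of $X$, the fields $X_j+\|X_j-X\|_\infty Y$ are admissible. Hence $R(X)\geq0$. In particular, $R(X)$ depends only on the restriction of $X\cdot N$ to $\Gamma$.

Let now $\rho$ be the signed distance to $\Gamma$, negative in $O_+\cup O_-$. It is $C^{1,1}$ near $\Gamma$, and we extend $N$ by $\nabla\rho$. Choose $\eta\in C_c^\infty((-1,1);[0,1])$ with $\eta=1$ near $0$ and $\eta'\leq0$ on $[0,1)$. For a Lipschitz function $f$, put $L(f)=R(f\eta(\rho/r)N)$. This does not depend on the small number $r>0$, and $R(X)=L(X\cdot N)$. Since $\chi_{U_t}$ is constant on each of the open sets $O_\pm$, we have $\rho\geq0$ $\mu_t$-a.e. Thus for $f\geq0$,
\begin{align*}
0\leq L(f)&=\int\Big\{\eta(\rho/r)\big(\dive_{M_t}(fN)+fv\cdot N\big)+\frac fr\,\eta'(\rho/r)\big(1-(n\cdot N)^2\big)\Big\}\,d\mu_t\\
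&\leq\int\eta(\rho/r)\big(\dive_{M_t}(fN)+fv\cdot N\big)\,d\mu_t.
\end{align*}
At $\mathscr{H}^{d-1}$-a.e.\ point of $M_t\cap\Gamma$ the two tangent spaces agree, $\dive_{M_t}(fN)=fH$ and $v=0$. Letting $r\to0$, we obtain $0\leq L(f)\leq\int_\Gamma fH\,d\mu_t$. By the Riesz representation theorem, $L(f)=\int_\Gamma f\lambda\,d\mu_t$ with $0\leq\lambda\leq H$. Extend $\lambda$ by zero off $\Gamma$. Then
\[
\int\dive_{M_t}X\,d\mu_t=-\int(v-\lambda N)\cdot X\,d\mu_t\qquad\text{for all } X\in C_c^1(\Omega;\R^d).
\]
So $h=v-\lambda N$, and $h\in L^2(\mu_t)$ because $H$ is bounded. This proves (6).
\end{proof}

\end{document}
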